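\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[left=3cm,right=3cm,top=3.4cm,bottom=3.4cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[$L^q$ dimensions of self-conformal measures]{On the $L^q$ dimensions of self-conformal measures and their convolutions}
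\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Shmerkin's theorem on the $L^q$ dimensions of self-similar measures to nonlinear systems. For a self-conformal measure of an exponentially separated analytic system on the line, with arbitrary overlaps, we show that the $L^q$ dimension is the least of three trivial upper bounds. We also determine by how much convolution improves the $L^q$ dimension. For non-overlapping systems satisfying a nonlinearity condition, which holds for continued fractions, the $L^q$ dimensions of any number of factors add up until they reach $1$ when $q\le 2$. If one such measure is convolved with an arbitrary self-similar measure, this holds for all $q\le\infty$. We obtain consequences for repeated convolutions and a nonlinear form of Furstenberg's intersection conjecture. The proofs rest on an independence property of the extremizers of an entropy functional.
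\end{abstract}

\maketitle

\section{Introduction}

Convolution spreads mass out, and the $L^q$ dimensions measure by how much. For a compactly supported probability measure $\nu$ on $\R$ and $q\in(1,\infty)$, let
\[
D(\nu,q)=\liminf_{n\to\infty}\frac{-\log\sum_{Q\in\cD_n}\nu(Q)^q}{(q-1)n},
\]
where $\cD_n$ is the partition into dyadic intervals of length $2^{-n}$ and $\log=\log_2$. The limit $D(\nu,\infty)$ as $q\to\infty$ is the Frostman exponent of $\nu$. We write $q'=q/(q-1)$.

Rossi and Shmerkin \cite{RS} proved that convolving with a uniformly perfect measure strictly increases any $L^q$ dimension smaller than $1$. They deduced that the Frostman exponents of the convolution powers of such a measure tend to $1$. Self-conformal measures are among their main examples, but the size of the gain is left unspecified. Here we ask for its exact value. A convolution is a projection of a product, in which the cylinders overlap heavily. So the question belongs with that of computing the $L^q$ dimensions of one overlapping system, and we treat the two together.

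For affine maps there is a detailed theory. Nazarov, Peres and Shmerkin \cite{NPS} computed the $L^2$ dimension of convolutions of non-resonant central Cantor measures. Shmerkin \cite{Sh} computed all $L^q$ dimensions of exponentially separated self-similar measures, and of non-resonant convolutions of homogeneous ones; see \cite{CS,SU} for extensions. For nonlinear maps, much is known about Hausdorff dimension. Rapaport \cite{Ra} treated exponentially separated analytic systems, and sums and convolutions were studied in \cite{Mo,HS}. Algom, Rodriguez Hertz and Wang \cite{ARW} recently proved absolute continuity of supercritical convolutions, and their introduction surveys further work. Such results concern typical points, whereas $L^q$ dimensions are governed by exponentially rare ones. The closest earlier result on the $L^q$ dimensions of overlapping nonlinear systems that we know of is due to Usuki \cite{Us}, and concerns M\"obius maps.

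An \emph{analytic system} is a finite family $\Phi=(f_a)_{a\in\cA}$ of at least two real analytic maps $f_a:[0,1]\to[0,1]$ with $0<|f_a'|<1$. For a word $u=a_1\cdots a_\ell$, put $f_u=f_{a_1}\circ\dots\circ f_{a_\ell}$ and $r_u=\max|f_u'|$. Let $\cW_n$ be the set of minimal words with $r_u\le2^{-n}$. By a \emph{self-conformal measure} we mean the image $\mu=\pi\mm$, under the coding map $\pi:\cA^\N\to[0,1]$, of the Gibbs measure $\mm$ of a H\"older potential. This includes Bernoulli measures with positive weights. We write $p_u=\mm[u]$ and
\[
T(q)=\lim_{n\to\infty}-\frac1n\log\sum_{u\in\cW_n}p_u^q .
\]
Equivalently, $T(q)$ is the value of $t$ for which $\sum_{|u|=\ell}p_u^qr_u^{-t}$ has zero exponential growth rate.

The system is \emph{exponentially separated} if there is $c>0$ such that, for infinitely many $\ell$, all distinct $u,u'\in\cA^\ell$ satisfy $\|f_u-f_{u'}\|_\infty\ge c^\ell$. We call it \emph{pointwise separated} if, for some $R$,
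\[
\liminf_{n\to\infty}\frac1n\log\sup_{x,y\in[0,1]}\#\{u\in\cW_n:|f_u(x)-y|\le2^{-Rn}\}=0 .
\]

\begin{theorem}\label{thm:overlaps}
Let $\mu$ be a self-conformal measure for an analytic system $\Phi$, and let $q\in(1,\infty)$.
\begin{enumerate}
\item[(a)] If $\Phi$ is exponentially separated, then
\[
D(\mu,q)=\min\Big\{1,\ \frac{T(q)}{q-1},\ q'D(\mu,\infty)\Big\}.
\]
\item[(b)] If $\Phi$ is pointwise separated, then $D(\mu,q)=\min\{1,T(q)/(q-1)\}$.
\end{enumerate}
\end{theorem}

The third term in (a) is the contribution of the single heaviest interval. Usuki \cite{Us} proved a dichotomy equivalent to (a) for M\"obius systems with Bernoulli weights, and showed that this term cannot be dropped in general. Unless $\mu$ is a Dirac mass it plays no role for $q$ near $1$. Letting $q\downarrow1$ therefore recovers Rapaport's dimension formula and extends it to Gibbs measures. For affine maps, exponential separation implies pointwise separation, so (b) contains Shmerkin's theorem on self-similar measures. It also has the following consequence.

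\begin{corollary}\label{cor:mobius}
Suppose that the maps of $\Phi$ are M\"obius transformations with algebraic coefficients, and that they freely generate a free group. Then $D(\mu,q)=\min\{1,T(q)/(q-1)\}$ for all self-conformal measures $\mu$ and all $q\in(1,\infty)$.
\end{corollary}

We turn to convolutions. Say that $\Phi$ is \emph{non-overlapping} if the intervals $f_a([0,1])$ have disjoint interiors. Write $\cN f=f''/f'$. For each left-infinite word $\theta=\cdots a_2a_1$ the limit
\[
\cN_\theta=\lim_{\ell\to\infty}\cN f_{a_\ell\cdots a_1}
\]
exists and is analytic. We call $\Phi$ \emph{fully nonlinear} if $\theta\mapsto\cN_\theta$ is injective. This is a separation condition on the dual system, in the sense of B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT}. For the continued fraction maps $x\mapsto1/(a+x)$ one has $\cN_\theta(x)=-2y/(1+yx)$ with $y=[0;a_1,a_2,\dots]$. Hence any finite set of at least two blocks of partial quotients, of a common length $\ge2$, defines a non-overlapping, fully nonlinear system.

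\begin{theorem}\label{thm:conv}
Let $k\ge2$. Let $\mu_1,\dots,\mu_{k-1}$ be self-conformal measures for non-overlapping, fully nonlinear analytic systems. Let $\mu_k$ be a self-conformal measure for an arbitrary analytic system. Then
\[
D(\mu_1*\dots*\mu_k,q)=\min\{1,\ D(\mu_1,q)+\dots+D(\mu_k,q)\}
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $q\in(1,2]$;
\item[(b)] $q\in(1,\infty]$, $k=2$, and the system of $\mu_2$ consists of affine maps.
\end{enumerate}
The same holds if the factors are dilated by arbitrary non-zero numbers.
\end{theorem}

No separation is assumed for the last factor, and there is no arithmetic hypothesis. The range of $q$ in (a) is optimal, and full nonlinearity cannot be weakened to the absence of a conjugacy to an affine system; see Examples \ref{ex:range} and \ref{ex:nonlinear}. For these measures the convergence in \cite[Corollary 3.6]{RS} takes only finitely many steps.

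\begin{corollary}\label{cor:powers}
Let $\mu$ be a self-conformal measure for a non-overlapping, fully nonlinear analytic system. Then $D(\mu^{*k},q)=\min\{1,kD(\mu,q)\}$ for all $k$ and $q\in(1,2]$. If $kD(\mu,2)\ge1$, then $D(\mu^{*2k},\infty)=1$.
\end{corollary}

The case $q=\infty$ of Theorem \ref{thm:conv} yields a nonlinear version of Furstenberg's intersection conjecture \cite{Fu}, whose original form was proved by Shmerkin \cite{Sh} and Wu \cite{Wu}. See Corollary \ref{cor:slices}.

Some questions remain. We do not compute $D(\mu,\infty)$ when the third term in Theorem \ref{thm:overlaps}(a) is active, and we do not treat three or more factors when $q>2$. Nor do we remove the separation hypothesis from Theorem \ref{thm:overlaps}, as is done for the Hausdorff dimension of self-similar measures in the preprint \cite{OA}.

The arguments of \cite{Sh,RS} use an inverse theorem for $L^q$ norms, which applies to genuine convolutions. We do not use it. Instead we write the $L^q$ norm as the minimum of an entropy functional, and show that under a minimizer the initial digits are almost independent of the later ones. The chain rule turns this into asymptotically exact independence on windows of boundedly many scales. On such a window the maps are affine, and Hochman's inverse theorem for entropy \cite{Ho} applies. Three ingredients are borrowed. Working at points where the $L^q$ spectrum is differentiable comes from \cite{Sh}. Splitting entropy into windows comes from \cite{HS,Ho}. Passing to Taylor polynomials on a small cylinder comes from \cite{Ra}.

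Section \ref{sec:prelim} fixes notation and recalls Hochman's theorem. Section \ref{sec:extremal} describes the minimizers. The theorems are proved in Section \ref{sec:proofs}, and intersections are discussed in Section \ref{sec:sets}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Self-conformal measures}

Implicit constants may depend on the systems, the measures and $q$, but never on words or scales. We use the standard bounded distortion estimates
\[
|f_u'|\asymp r_u,\qquad r_{us}\asymp r_ur_s,\qquad p_{us}\asymp p_up_s,\qquad |f_u^{(j)}|\lesssim_j r_u\quad(j\ge1).
\]
The functions $\cN f_u$ are holomorphic and uniformly bounded on a fixed complex neighbourhood of $[0,1]$, and
\begin{equation}\label{eq:cocycle}
\cN f_{us}=(\cN f_u\circ f_s)f_s'+\cN f_s .
\end{equation}
In particular the limit defining $\cN_\theta$ is uniform, and it is continuous in $\theta$.

The function $T$ is concave and smooth. The number $qT'(q)-T(q)$ is the ratio of entropy to Lyapunov exponent for the equilibrium state of a H\"older potential, so it is positive; see \cite{Bo}. Hence
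\begin{equation}\label{eq:strict}
q\mapsto T(q)/q\ \text{ is strictly increasing.}
\end{equation}
If $\Phi$ is non-overlapping, then an interval of length $2^{-n}$ meets $O(1)$ of the intervals $f_u([0,1])$, $u\in\cW_n$. In that case $T(q)=(q-1)D(\mu,q)$, and the $\liminf$ defining $D(\mu,q)$ is a limit.

\begin{lemma}\label{lem:dual}
Let $\Phi$ be fully nonlinear. There are $A,\ell_0$ such that the following holds for large $n$. Let $w,w'\in\cW_n$ have equal length and differ somewhere after their first $\ell_0$ letters. Then, for every word $u$ and every interval $J\subset[0,1]$ with $|J|\ge2^{-2n}$,
\[
\sup_J|\cN f_{uw}-\cN f_{uw'}|\ge2^{-An}.
\]
\end{lemma}

\begin{proof}
The functions $h=\cN_\theta-\cN_{\theta'}$, where $\theta$ and $\theta'$ end in different letters, form a compact family of non-zero analytic functions. So there is $d$ such that $\max_{j\le d}|h^{(j)}(x)|\gtrsim1$ for all such $h$ and all $x\in[0,1]$. If $\ell_0$ is large, the same is true for $h=\cN f_b-\cN f_{b'}$, where $b,b'$ are words longer than $\ell_0$ that end in different letters. By Taylor's theorem, $\sup_{J'}|h|\gtrsim|J'|^d$ for every interval $J'\subset[0,1]$.

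Now write $uw=bs$ and $uw'=b's$ with $b,b'$ of this kind. By \eqref{eq:cocycle}, $\cN f_{uw}-\cN f_{uw'}=(h\circ f_s)f_s'$. Since $r_s\gtrsim2^{-n}$, the claim follows on taking $J'=f_s(J)$.
\end{proof}

\subsection{Discretizations and entropy}

We write $[t]_n=\lfloor2^nt\rfloor$. Shannon entropy is denoted by $H$ and mutual information by $\MI$. One discrete random variable \emph{almost determines} another if, given the first, the second has $O(1)$ possible values. The corresponding conditional entropy is then $O(1)$.

Fix $k\ge1$ analytic systems with Gibbs measures $\mm_1,\dots,\mm_k$. Let $\Omega$ be the product of the $k$ symbolic spaces and $\mm=\prod\mm_i$. From now on $\cW_n$ denotes the product of the $k$ sets of words defined above. For $w=(w^{(1)},\dots,w^{(k)})$, the maps $f_w:[0,1]^k\to[0,1]^k$ and $\pi:\Omega\to[0,1]^k$ act coordinatewise, and $p_w=\mm[w]$. Each $\omega\in\Omega$ has a unique prefix $\omega|_n\in\cW_n$. For a probability measure $P$ on $\Omega$, let
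\[
K_n(P)=\sum_{w\in\cW_n}P[w]\log\frac{P[w]}{p_w}\ge0 .
\]

\begin{lemma}\label{lem:gibbs}
Let $\omega$ have law $P$, and let $\Xi$ be a function of $\omega|_n$. Then
\begin{align}
qK_n(P)+(q-1)H(\Xi)&\ge-\log\sum_e\mm(\Xi=e)^q,\label{eq:gibbs}\\
K_n(P)+H(\Xi)&\ge-\log\max_e\mm(\Xi=e).\label{eq:gibbsinf}
\end{align}
Equality holds in \eqref{eq:gibbs} for a suitable $P$.
\end{lemma}

\begin{proof}
Put $P_e=P(\Xi=e)$ and $\mm_e=\mm(\Xi=e)$. By the log-sum inequality, $K_n(P)\ge\sum P_e\log(P_e/\mm_e)$, which gives \eqref{eq:gibbsinf}. It also shows that the left side of \eqref{eq:gibbs} is at least $\sum P_e\log(P_e/\mm_e^q)\ge-\log\sum\mm_e^q$. Equality holds when $dP/d\mm$ is proportional to $\mm_\Xi^{q-1}$.
\end{proof}

\subsection{An inverse theorem for the entropy of convolutions}

For a probability measure $\rho$ on $\R$, let $H_L(\rho)$ be its entropy with respect to $\cD_L$. Given $\ell$, put $h_i(\rho)=(H_{i+\ell}(\rho)-H_i(\rho))/\ell\in[0,1]$. If $\rho$ is supported on a fixed bounded interval, then
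\[
H_L(\rho)/L=\avg_{0\le i\le L-\ell}h_i(\rho)+O(\ell/L).
\]
The next statement is \cite[Theorem 2.7]{Ho}, after averaging over components and rescaling by a power of $2$.

\begin{theorem}[Hochman]\label{thm:hochman}
Fix a bounded interval. For all $\eps>0$ and $\ell\in\N$ there is $\delta>0$ such that the following holds for large $L$. Let $\rho,\sigma$ be probability measures on the interval with $H_L(\rho*\sigma)<H_L(\rho)+\delta L$. Then there are disjoint sets $S,S'\subset\{0,\dots,L-\ell\}$ with $|S\cup S'|\ge(1-\eps)L$, such that $h_i(\rho)\ge1-\eps$ for $i\in S$ and $h_i(\sigma)\le\eps$ for $i\in S'$.
\end{theorem}

Let $0\le\gamma<1$. The conclusion of the theorem gives $H_L(\sigma)/L\le|S|/L+O(\eps)$. It also gives
\[
\avg_ih_i(\rho)\ge\gamma+(1-\gamma)|S|/L-\avg_i(\gamma-h_i(\rho))_+-O(\eps).
\]
So, for large $L$, the conclusion implies
\begin{equation}\label{eq:hochman}
(1-\gamma)\frac{H_L(\sigma)}L\le\frac{H_L(\rho)}L-\gamma+\avg_i(\gamma-h_i(\rho))_++O(\eps).
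\end{equation}

\section{Measures that realize the $L^q$ dimension}\label{sec:extremal}

\subsection{The uniform $L^q$ spectrum}

Let $\cF(C)$ be the set of functions on $[0,1]^k$ of the form
\[
F(x)=b+\sum_{i=1}^k\lambda_i\frac{f_{u_i}(x_i)}{r_{u_i}},\qquad b\in\R,\quad C^{-1}\le|\lambda_i|\le C,
\]
where $u_i$ is a possibly empty word of the $i$th system. Then $|\partial_iF|\asymp_C1$, and the derivatives of $F$ of each positive order are uniformly bounded. For $w\in\cW_n$ define
\[
F_w=2^nF\circ f_w .
\]
This function lies in $\cF(C')$, where $C'$ does not depend on $n$ or $w$. Below, $C$ stays bounded and implicit constants may depend on it.

A \emph{pair} $(F,P)$ consists of such a function and a probability measure on $\Omega$. With $\omega$ distributed according to $P$, set
\[
H_n(F,P)=H([F(\pi\omega)]_n),\qquad \cJ_n(F,P)=qK_n(P)+(q-1)H_n(F,P).
\]
Lemma \ref{lem:gibbs}, applied to $\Xi=[F(f_{\omega|_n}(0))]_n$, shows that
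\begin{equation}\label{eq:var}
\inf_P\cJ_n(F,P)=-\log\sum_{Q\in\cD_n}(F\pi\mm)(Q)^q+O(1).
\end{equation}
Write $\omega=w\xi$ with $w=\omega|_n$, and let $P_w$ be the law of $\xi$ given $w$.

\begin{lemma}\label{lem:chain}
For all pairs and all $n,m$,
\begin{equation}\label{eq:chain}
\cJ_{n+m}(F,P)\ge\cJ_n(F,P)+\E\,\cJ_m(F_w,P_w)-O(1).
\end{equation}
For all large $C$, the limit
\[
\tau(q)=\lim_{n\to\infty}\frac1n\inf_{F\in\cF(C)}\inf_P\cJ_n(F,P)
\]
exists and does not depend on $C$. It is concave in $q$.
\end{lemma}

\begin{proof}
Given $w$, the words $\omega|_{n+m}$ and $\xi|_m$ almost determine each other. Together with $p_{ws}\asymp p_wp_s$, this gives $K_{n+m}(P)=K_n(P)+\E K_m(P_w)+O(1)$. Put $Y=F(\pi\omega)$. Since $w$ almost determines $[Y]_n$,
\[
H([Y]_{n+m}\mid[Y]_n)\ge H([Y]_{n+m}\mid w)-O(1)=\E H_m(F_w,P_w)-O(1).
\]
This proves \eqref{eq:chain}.

Let $j_n(C)$ be the double infimum. Given $F\in\cF(C)$, fix $s$ with $2^s>C$. In the $i$th coordinate, stop at the first word $w^{(i)}$ for which $2^s|\lambda_i|r_{u_iw^{(i)}}\le r_{u_i}$. This splits $\Omega$ into $O_C(1)$ cylinders. On each of them $2^sF\circ f_w\in\cF(C_0)$, where $C_0$ depends only on the systems. By \eqref{eq:var}, $j_n(C)=j_n(C_0)+O_C(1)$ for $C\ge C_0$. Hence \eqref{eq:chain} makes $j_n$ superadditive up to a constant. Also $0\le j_n\le(q-1)n+O(1)$, so the limit exists. Finally, each $j_n$ is an infimum of affine functions of $q$.
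\end{proof}

Thus $\cJ_m\ge\tau m-o(m)$ uniformly over pairs, and $(q-1)D(F\pi\mm,q)\ge\tau(q)$ for every $F$. Our task is to bound $\tau$ from below. Since $\tau$ is concave, and the bounds we aim for are continuous, it suffices to do so at points of differentiability. \emph{We fix such a point $q$, and assume that $\tau=\tau(q)<q-1$.} Put
\[
\gamma=q\tau'(q)-\tau(q).
\]
A sequence of random pairs is \emph{extremal at level $m$}, where $m\to\infty$ along the sequence, if $\E\,\cJ_m\le\tau m+o(m)$.

\begin{lemma}\label{lem:extremal}
Let $(F,P)$ be extremal at level $m$.
\begin{enumerate}
\item[(a)] $\E|K_m+H_m-\tau'(q)m|=o(m)$ and $\E|H_m-\gamma m|=o(m)$. In particular $0\le\gamma<1$.
\item[(b)] Let $E$ be an event, depending on the pair and on $\omega$, whose probability is bounded below. Then the random pair obtained by conditioning on $E$ is extremal at level $m$.
\end{enumerate}
\end{lemma}

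\begin{proof}
The uniform lower bound on $\cJ_m$ gives $\E|\cJ_m-\tau m|=o(m)$. Replacing $q$ by $q+t$ adds $t(K_m+H_m)$ to $\cJ_m$, so
\[
\cJ_m+t(K_m+H_m)\ge\tau(q+t)m-o(m).
\]
Taking small $t$ of either sign gives the first claim in (a). The second follows from $H_m=q(K_m+H_m)-\cJ_m$. Since $K_m\ge0$, we have $(q-1)\gamma\le\tau<q-1$.

For (b), splitting $P$ according to $E$ increases $K_m$ by at most $1$ on average, and does not increase $H_m$ on average. Both parts satisfy $\cJ_m\ge\tau m-o(m)$, and the claim follows.
\end{proof}

\subsection{Independence}

Fix a large integer $R$ and let $N=Rn$. For each $n$ choose a non-random pair $(F,P)$ with
\[
\cJ_{n+N}(F,P)=\tau(n+N)+o(n).
\]
Let $\omega$ have law $P$. We use the following notation until the end of Section \ref{sec:proofs}:
\[
\omega=w\xi,\quad w=\omega|_n,\quad v_j=\xi|_j,\quad v=v_N,\quad x=f_v(0),\quad z=[F_w(0)]_0 .
\]
Thus $z$ is a function of $w$, and it records the position of $F(\pi\omega)$ at scale $2^{-n}$. Write $\xi=v_j\xi_j$. Let $F_j=2^jF_w\circ f_{v_j}$, and let $P_j$ be the law of $\xi_j$ given $(w,v_j)$.

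Repeated use of \eqref{eq:chain} and of the uniform lower bound on $\cJ$ shows that $(F,P)$ is extremal at level $n$. It also shows that $(F_j,P_j)$ is extremal at level $m$ whenever $m\ge n$ and $j+m\le N$.

\begin{proposition}\label{prop:main}
As $n\to\infty$,
\[
\MI(w;v)=o(n)\qquad\text{and}\qquad H([F_w(x)]_N\mid v,z)=o(n).
\]
\end{proposition}

\begin{proof}
Let $L$ be a large constant. Sums and averages over $j$ run over $L\Z\cap[0,N-2L]$. We write $\eps_L$ for any quantity that tends to $0$ when first $n\to\infty$ and then $L\to\infty$. By \eqref{eq:chain},
\begin{equation}\label{eq:local}
\avg_j\E\,\cJ_L(F_j,P_j)\le(\tau+\eps_L)L .
\end{equation}
The same argument applies to any translate of $L\Z$, and hence to the average over all integers in $[0,N-L]$.

The gradients $\nabla F_w$ form a bounded equicontinuous family. Split it into $O_L(1)$ classes of diameter at most $2^{-L}$ in the supremum norm, and let $\kappa$ be the class of $w$. Using one representative of each class, we obtain functions $\bar F_j$ that depend only on $(v_j,\kappa)$ and satisfy
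\begin{equation}\label{eq:freeze}
F_j=F_j(0)+\bar F_j+O(2^{-L}),\qquad \bar F_j(0)=0 .
\end{equation}

\smallskip
\emph{Step 1: the first claim.} Let $\bar P_j$ be the law of $\xi_j$ given $(v_j,\kappa)$, and let
\[
\Delta_j=\MI\big(w;\,\xi_j|_L\ \big|\ v_j,\kappa\big).
\]
Forgetting $w$ raises the entropy of $\xi_j|_L$ by exactly $\Delta_j$. By \eqref{eq:freeze}, it raises the entropy of the image at scale $2^{-L}$ by at most $\Delta_j+O(1)$. That is,
\begin{align*}
\E K_L(\bar P_j)&=\E K_L(P_j)-\Delta_j,\\
\E H_L(\bar F_j,\bar P_j)&\le\E H_L(F_j,P_j)+\Delta_j+O(1).
\end{align*}
These two terms enter $\cJ_L$ with weights $q$ and $q-1$. Therefore
\[
\tau L-o(L)\le\E\,\cJ_L(\bar F_j,\bar P_j)\le\E\,\cJ_L(F_j,P_j)-\Delta_j+O(1).
\]
By \eqref{eq:local}, $\avg_j\Delta_j\le\eps_LL$. The chain rule for mutual information now gives
\[
\MI(w;v)\le O_L(1)+\sum_j(\Delta_j+O(1))\le O_L(1)+\eps_LN .
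\]
The left side does not depend on $L$, so it is $o(n)$.

\smallskip
\emph{Step 2: independence in each window.} Given $v_j$, the word $\xi_j|_L$ is determined by $v_{j+2L}$. Hence, for every fixed large $L$,
\begin{equation}\label{eq:indep}
\sum_j\Delta_j\le\sum_j\MI(w;v_{j+2L}\mid v_j,\kappa)\le2\,\MI(w;v)=o(n).
\end{equation}
Let $Z_j$ and $X_j$ be the numbers $F_j(0)$ and $\bar F_j(f_{\xi_j|_L}(0))$, rounded down to multiples of $2^{-L}$. Put $y=F_w(\pi\xi)$. By \eqref{eq:freeze},
\begin{equation}\label{eq:sum}
2^jy=Z_j+X_j+O(2^{-L}),\qquad X_j=O(1).
\end{equation}
Let $\cG_j=(v_j,\kappa,[Z_j]_0)$. Let $\rho_j$ and $\sigma_j$ be the laws of $X_j$ and $Z_j-[Z_j]_0$ given $\cG_j$.

The variable $Z_j$ is a function of $(w,v_j)$, and $X_j$ is a function of $(v_j,\kappa,\xi_j|_L)$. So $\MI(X_j;Z_j\mid\cG_j)\le\Delta_j$. Given $\cG_j$, both variables take $O(2^L)$ values. By \eqref{eq:indep}, Pinsker's inequality and the continuity of entropy,
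\[
\avg_j\big|H(X_j+Z_j\mid\cG_j)-\E H_L(\rho_j*\sigma_j)\big|\longrightarrow0\qquad(n\to\infty).
\]

\smallskip
\emph{Step 3: entropy does not grow.} By \eqref{eq:sum},
\[
H(X_j+Z_j\mid\cG_j)\le H([y]_{j+L}\mid[y]_j)+O(1).
\]
The entropies on the right telescope. By Lemma \ref{lem:extremal}, their sum is at most
\[
H([y]_N\mid[y]_0)=H_{n+N}(F,P)-H_n(F,P)=\gamma N+o(n).
\]
Thus $\avg_j\E H_L(\rho_j*\sigma_j)\le(\gamma+\eps_L)L$.

On the other hand, conditioning on $w$ gives $\E H_L(\rho_j)\ge\E H_L(F_j,P_j)-O(1)$. By \eqref{eq:local} and Lemma \ref{lem:extremal}, the average of this is at least $(\gamma-\eps_L)L$. Since $H_L(\rho_j*\sigma_j)\ge H_L(\rho_j)-O(1)$ always holds, we conclude that
\begin{equation}\label{eq:nogrowth}
\begin{gathered}
\avg_j\E H_L(\rho_j)=(\gamma+\eps_L)L,\\
\avg_j\E\big|H_L(\rho_j*\sigma_j)-H_L(\rho_j)\big|=\eps_LL .
\end{gathered}
\end{equation}

\smallskip
\emph{Step 4: the second claim.} Fix $\eps>0$, and let $\ell$ be a constant with $2\ell\le L$. For $0\le i\le L-\ell$, the variables $(w,v_{j+i})$ almost determine $[X_j]_i$. Given these variables, $2^iX_j$ is a translate of $F_{j+i}(\pi\xi_{j+i})$, up to $O(2^{-\ell})$. Conditioning reduces entropy, so
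\[
h_i(\rho_j)\ge\frac1\ell\,\E\big[H_\ell(F_{j+i},P_{j+i})\mid\cG_j\big]-O(1/\ell).
\]
Apply \eqref{eq:local}, averaged over all integers and with $\ell$ in place of $L$, together with Lemma \ref{lem:extremal}. We can then fix $\ell=\ell(\eps)$ such that, for every $L\ge2\ell$ and all large $n$,
\[
\avg_j\avg_i\E(\gamma-h_i(\rho_j))_+\le\eps .
\]
Take $\delta$ from Theorem \ref{thm:hochman}. By \eqref{eq:nogrowth}, the hypothesis of that theorem holds for $\rho_j,\sigma_j$ with probability $1-\eps_L$, on average over $j$. Taking expectations in \eqref{eq:hochman} yields
\[
(1-\gamma)\avg_j\E H_L(\sigma_j)\le(O(\eps)+\eps_L)L .
\]
Finally, $X_j$ is determined by $(v,\kappa)$. So \eqref{eq:sum} gives
\begin{align*}
H([y]_N\mid v,z)&\le O_L(1)+\sum_jH([y]_{j+L}\mid[y]_j,v,\kappa)\\
&\le O_L(1)+\sum_j\big(\E H_L(\sigma_j)+O(1)\big).
\end{align*}
Since $\gamma<1$ and $\eps$ is arbitrary, this is $o(n)$. As $y=F_w(x)+O(2^{-N})$, the proof is complete.
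\end{proof}

Because $z$ is a function of $w$, we have $\MI(w;v\mid z)\le\MI(w;v)$. Hence, for any function $U$ of $w$,
\begin{equation}\label{eq:forget}
H(U\mid z)\le H(U\mid v,z)+o(n).
\end{equation}

\section{Computation of the $L^q$ dimensions}\label{sec:proofs}

\subsection{From values to derivatives}

Say that a real random variable $U$ is \emph{known to order $M$} if $H([U]_M\mid v,z)=o(n)$. By Proposition \ref{prop:main}, $F_w(x)$ is known to order $N$. We will show that the derivatives of $F_w$ are known too, and then recover $w$ from them. Fix a coordinate $i$, and let $x_i$ be the $i$th coordinate of $x$.

\begin{lemma}\label{lem:derivative}
Let $\zeta$ be either $z$ or $(z,(v^{(j)})_{j\ne i})$. Let $G$ be a function on $[0,1]$ that is determined by $(w,\zeta)$ and satisfies $|G'|,|G''|=O(1)$. Let $2m\le M\le N$. Suppose that $G(x_i)$ is known to order $M$, and that
\begin{equation}\label{eq:spread}
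\PP\big(|x_i-t|\le2^{m-M}\big)\to0\quad\text{whenever $t$ is a function of }(w,v_m,\zeta).
\end{equation}
Then $G'(x_i)$ is known to order $m$.
\end{lemma}

\begin{proof}
Let $\tilde v$ be a conditionally independent copy of $v$ given $(w,v_m,\zeta)$, with associated point $\tilde x$. Then $|x_i-\tilde x_i|\lesssim2^{-m}$. By \eqref{eq:spread}, $|x_i-\tilde x_i|>2^{m-M}$ with probability tending to $1$. On this event, the difference quotient computed from $[G(x_i)]_M$ and $[G(\tilde x_i)]_M$ equals $G'(x_i)+O(2^{-m})$. The complementary event contributes $o(m)$ to the entropy. Hence
\[
H([G'(x_i)]_m\mid v,\tilde v,z)=o(n).
\]
Since $G'(x_i)$ is a function of $(w,v)$, removing $\tilde v$ from the conditioning costs at most
\[
\MI(w;\tilde v\mid v,z)\le\MI(w,v;\tilde v\mid v_m,\zeta)=\MI(w;\tilde v\mid v_m,\zeta)\le\MI(w;v)=o(n).\qedhere
\]
\end{proof}

Call the $i$th coordinate \emph{active} if there is $c>0$ such that every random pair that is extremal at a level $m$ satisfies
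\[
\E H([(\pi\omega)_i]_m)\ge cm-o(m).
\]

\begin{lemma}\label{lem:jets}
Suppose that the $i$th coordinate is active. Let $d\ge1$ and $R\ge3^dd$. Let $G_w$ be functions on $[0,1]$ with $|G_w^{(j)}|=O_j(1)$ for $j\ge1$, and suppose that $G_w(x_i)$ is known to order $3^ddn$. Then $G_w^{(j)}(x_i)$ is known to order $dn$ for all $0\le j\le d$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:derivative} $d$ times, with $\zeta=z$ and $M=3m$. It remains to check \eqref{eq:spread}. Suppose that the event $E=\{|x_i-t|\le2^{-2m}\}$ has probability bounded below along a subsequence. By Lemma \ref{lem:extremal}(b), the pair $(F_m,P_m)$ conditioned on $E$ is extremal at level $m$. But on $E$, the point $(\pi\xi_m)_i$ lies in an interval of length $O(2^{-m})$ determined by $(w,v_m)$. This is impossible for an active coordinate.
\end{proof}

Let $J=f_{v_n^{(i)}}([0,1])$. This interval contains $x_i$ and has length $\asymp2^{-n}$. By Taylor's theorem, the conclusion of Lemma \ref{lem:jets} gives a discrete random variable $\Theta$ with $H(\Theta\mid v,z)=o(n)$ such that
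\begin{equation}\label{eq:taylor}
(\Theta,v)\text{ determines }G_w\text{ and }G_w'\text{ on }J\text{ up to }O(2^{-dn}).
\end{equation}

\begin{lemma}\label{lem:recover}
Suppose that the $i$th system is fully nonlinear and the $i$th coordinate is active. There is $B$, depending only on the system, with the following property. If $R\ge B$ and $\partial_iF_w(x)$ is known to order $Bn$, then $H(w^{(i)}\mid z)=o(n)$.
\end{lemma}

\begin{proof}
The function $G_w=\partial_iF_w$ depends only on the $i$th variable. It satisfies $|G_w|\asymp1$ and $G_w'/G_w=\cN f_{u_iw^{(i)}}$, where $u_i$ is the non-random word in the definition of $F$. Take $d$ larger than the constant $A$ of Lemma \ref{lem:dual}, and put $B=3^dd$.

By \eqref{eq:taylor} and Lemma \ref{lem:dual}, the word $w^{(i)}$ is determined by $(\Theta,v)$, its length and its first $\ell_0$ letters. The last two have entropy $O(\log n)$. So $H(w^{(i)}\mid v,z)=o(n)$, and \eqref{eq:forget} finishes the proof.
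\end{proof}

\subsection{Overlapping systems}

\begin{proof}[Proof of Theorem \ref{thm:overlaps}]
The sum $\sum_Q\mu(Q)^q$ is at least a constant times each of $2^{-(q-1)n}$, $\sum_{\cW_n}p_u^q$ and $\max_Q\mu(Q)^q$. This gives the upper bounds.

For the lower bounds take $k=1$, so that every $F$ is bi-Lipschitz. As explained in Section \ref{sec:extremal}, we may assume that $\tau$ is differentiable at $q$ and that $\tau<q-1$. Observe that
\begin{equation}\label{eq:goal}
H(w\mid v,z)=o(n)\text{ along a subsequence}\quad\Longrightarrow\quad\tau\ge T(q).
\end{equation}
Indeed, \eqref{eq:forget} then gives $H(w)\le H_n(F,P)+o(n)$. By \eqref{eq:gibbs} with $\Xi=w$, we obtain $\tau n+o(n)=\cJ_n(F,P)\ge T(q)n-o(n)$.

For (b), take $R$ at least as large as in the definition of pointwise separation. The word $v$ determines $x$, and $[F_w(x)]_N$ determines $f_w(x)$ up to $O(2^{-n-N})$. Along a subsequence, these data leave $2^{o(n)}$ possibilities for $w$. So Proposition \ref{prop:main} and \eqref{eq:goal} give $\tau\ge T(q)$.

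For (a), suppose first that $\gamma=0$, so that $\tau=q\tau'(q)$. By Lemma \ref{lem:extremal} and \eqref{eq:gibbsinf},
\[
\tau'(q)n+o(n)=K_n(P)+H_n(F,P)\ge D(\mu,\infty)n-o(n).
\]
Hence $\tau\ge qD(\mu,\infty)$.

Suppose now that $\gamma>0$. By Lemma \ref{lem:extremal}, the only coordinate is active. Separation at length $\ell$ passes to shorter words of equal length, because adding a common prefix can only decrease $\|f_u-f_{u'}\|_\infty$. So there are $A$ and infinitely many $n$ for which
\[
\|f_{ws}-f_{w's}\|_\infty\ge2^{-An}
\]
whenever $w,w',s\in\cW_n$ and $w\ne w'$ have equal length. Take $d>A$ and $R=3^dd$, and apply Lemma \ref{lem:jets} to $G_w=F_w$. By \eqref{eq:taylor}, $(\Theta,v)$ determines $f_{wv_n}$ up to $O(2^{-dn})$. Together with the length of $w$, it therefore determines $w$. Now \eqref{eq:goal} gives $\tau\ge T(q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mobius}]
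We check pointwise separation. Represent the maps by matrices of determinant $1$ over a number field. Fix $x,y$, and let $W$ be the set of $u\in\cW_n$ with $|f_u(x)-y|\le2^{-Rn}$. Choose $u_0\in W$, and put $g_u=f_{u_0}^{-1}f_u$ for $u\in W$.

The matrices $g_u$ have norm $2^{O(n)}$. In an orthonormal basis whose first vector is parallel to $(x,1)$, they are upper triangular up to $2^{-Rn+O(n)}$. Hence, for $u,u'\in W$,
\[
\big|\operatorname{tr}(g_ug_{u'}g_u^{-1}g_{u'}^{-1})-2\big|\le2^{-Rn+O(n)} .
\]
This trace lies in a fixed number field and has logarithmic height $O(n)$. By Liouville's inequality, it equals $2$ if $R$ is large. Then $g_u$ and $g_{u'}$ share an eigenvector, so they generate a solvable group. Since they lie in a free group, they commute. All the $g_u$ thus belong to one cyclic subgroup, which has $O(n)$ elements of word length $O(n)$. The $g_u$ are distinct, so $\#W=O(n)$.
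\end{proof}

\subsection{Convolutions}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Let $T_i$ be the function $T$ of the $i$th measure, and put
\[
\Sigma(q)=(q-1)\sum_{i\le k}D(\mu_i,q)=\sum_{i<k}T_i(q)+(q-1)D(\mu_k,q).
\]
The $L^q$ sum of a convolution is at least a constant times the product of the $L^q$ sums of the factors. This gives the upper bound. All convolutions of dilates have the form $F\pi\mm$. So it suffices to prove
\begin{equation}\label{eq:uniform}
\tau(q)\ge\min\{q-1,\Sigma(q)\}
\end{equation}
at points of differentiability, with $q<2$ in case (a). The remaining values of $q$, including $2$ and $\infty$, follow by taking limits. As before, we assume $\tau<q-1$.

For any pair and any level $m$, apply \eqref{eq:gibbs} with
\[
\Xi=\big((\omega^{(i)}|_m)_{i<k},\ [f_{\omega^{(k)}|_m}(0)]_m\big).
\]
The last entry is almost determined by the others together with $[F(\pi\omega)]_m$. Therefore
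\begin{equation}\label{eq:transversal}
\cJ_m(F,P)+(q-1)H\big((\omega^{(i)}|_m)_{i<k}\ \big|\ [F(\pi\omega)]_m\big)\ge\Sigma(q)m-o(m).
\end{equation}
Taking $m=n$, we see that \eqref{eq:uniform} follows once we show that
\begin{equation}\label{eq:goal2}
H(w^{(i)}\mid z)=o(n)\qquad\text{for all }i<k .
\end{equation}

\smallskip
\emph{Case} (b). We may assume $\tau<\Sigma(q)$. Then \eqref{eq:transversal} shows that the first coordinate is active, since the first system is non-overlapping. As the second system is affine,
\[
F_w(x)=G_w(x_1)+\lambda_wx_2 .
\]
Here $\lambda_w$ depends only on how often each letter occurs in $w^{(2)}$, so it has entropy $O(\log n)$. By Proposition \ref{prop:main}, $G_w(x_1)$ is known to order $N$. If $R$ is large, Lemma \ref{lem:jets} shows that $G_w'(x_1)=\partial_1F_w(x)$ is known to order $Bn$. Lemma \ref{lem:recover} gives \eqref{eq:goal2}.

\smallskip
\emph{Case} (a). Fix $i<k$. For an arbitrary pair $(F,P)$ and a level $m$, let
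\[
U=\omega^{(i)}|_m,\qquad V=(\omega^{(j)}|_m)_{j\ne i},\qquad \Lambda=-\E\log p_U .
\]
We claim that there is $c>0$ such that every random pair that is extremal at level $m$ satisfies
\begin{equation}\label{eq:free}
\E H(U\mid V)\ge cm-o(m).
\end{equation}

Define $P'$ as follows. Keep the joint law of the coordinates other than $i$. Replace the $i$th coordinate by an independent one, whose prefix $U'\in\cW_m$ gives equality in \eqref{eq:gibbs} for the $i$th system. Removing the old coordinate lowers $K_m$ by $\Lambda-H(U\mid V)$. Since $F$ is a sum of functions of one variable,
\[
H_m(F,P')\le H_m(F,P)+H(U)+H(U')+O(1).
\]
Consequently
\[
\cJ_m(F,P')\le\cJ_m(F,P)-q\Lambda+qH(U\mid V)+(q-1)H(U)+T_i(q)m+o(m).
\]
Next, \eqref{eq:gibbs} for the $i$th system with exponent $q'$ reads $q'\Lambda-H(U)\ge T_i(q')m-o(m)$. Multiply this by $q-1$, and use $\cJ_m(F,P')\ge\tau m-o(m)$. For extremal pairs we obtain
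\[
\E H(U\mid V)\ge\Big(\frac{T_i(q')}{q'}-\frac{T_i(q)}q\Big)m-o(m).
\]
Since $q<2$, we have $q'>q$, and \eqref{eq:free} follows from \eqref{eq:strict}. In particular the $i$th coordinate is active.

Return to the pair of Section \ref{sec:extremal}. We apply Lemma \ref{lem:derivative} with $\zeta=(z,(v^{(j)})_{j\ne i})$, $M=N$ and $m=\lfloor\eta N\rfloor$, where $\eta>0$ is small. The function $G$ is $F_w$, with all variables except the $i$th frozen at their values in $x$.

Suppose that \eqref{eq:spread} fails. Then, along a subsequence, an event $E=\{|x_i-t|\le2^{m-N}\}$ has probability bounded below. The pair $(F_m,P_m)$ conditioned on $E$ is extremal at level $N-m$. For this pair and this level, $V$ almost determines $t$. Since the $i$th system is non-overlapping, $t$ leaves $2^{O(m)}$ possibilities for $U$. So $H(U\mid V)=O(\eta N)$. This contradicts \eqref{eq:free} if $\eta$ is small enough, independently of $R$.

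Thus $\partial_iF_w(x)$ is known to order $\lfloor\eta N\rfloor$. Taking $R\ge2B/\eta$, Lemma \ref{lem:recover} gives \eqref{eq:goal2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:powers}]
The first statement is a special case of Theorem \ref{thm:conv}(a). The second follows from it and from the inequality $D(\nu*\nu,\infty)\ge D(\nu,2)$, which is \cite[Lemma 3.5]{RS}.
\end{proof}

\begin{example}\label{ex:range}
Let $\mu$ be the normalized Hausdorff measure on a non-overlapping, fully nonlinear attractor of dimension $\alpha\le1/2$, and let $\tilde\mu$ be its reflection. As in \cite[Example 4.4]{RS}, $(\mu*\tilde\mu)(B(0,r))\gtrsim r^\alpha$. Hence $D(\mu*\tilde\mu,q)\le q'\alpha<2\alpha$ for every $q>2$. So Theorem \ref{thm:conv}(a) fails beyond $q=2$.
\end{example}

\begin{example}\label{ex:nonlinear}
To the two maps defining the middle-thirds set, add a non-affine analytic contraction with image in the central gap. The resulting system is not analytically conjugate to an affine one. Give the new map weight $\eps$, and the other two equal weights. Let $\mu$ be the resulting measure, and let $\mu_0$ be the Cantor--Lebesgue measure. For fixed $q$, we have $D(\mu,q)\to1/\log3>1/2$ as $\eps\to0$. Keeping only the words in the two affine maps shows that
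\[
D(\mu*\mu,q)\le D(\mu_0*\mu_0,q)+O(\eps)\le\frac{3}{2\log3}+O(\eps)<1 .
\]
So, in contrast with the results on Hausdorff dimension, some nonlinearity in the system as a whole is not enough.
\end{example}

\section{Applications to dimensions of intersections}\label{sec:sets}

The bound \eqref{eq:uniform} is uniform over $\cF(C)$, and so it controls every slice of a product set. Call a subset of an attractor \emph{invariant} if it is the image of a closed shift-invariant set under the coding map.

\begin{corollary}\label{cor:slices}
Let $A$ be an invariant set of a non-overlapping, fully nonlinear analytic system. Let $B$ be an invariant set of a non-overlapping affine system. Then, for every $C^1$ diffeomorphism $g$ of $\R$,
\[
\overline{\dim}_B(A\cap g(B))\le\max\{0,\ \dim_HA+\dim_HB-1\}.
\]
In particular this holds if $A$ is a closed Gauss-invariant set of irrationals with uniformly bounded partial quotients, and $B$ is a closed set invariant under $x\mapsto bx\bmod1$ for an integer $b\ge2$.
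\end{corollary}

\begin{proof}
Suppose first that $A$ and $B$ are the whole attractors, of dimensions $d_1$ and $d_2$. Put $s=\max\{0,d_1+d_2-1\}$. Take the Gibbs measures with $p_u\asymp r_u^{d_i}$, so that $T_i(q)=(q-1)d_i$.

Fix $\eps>0$ and $C$. Apply \eqref{eq:var} and \eqref{eq:uniform} with $q$ large. For large $L$ and all $F\in\cF(C)$, every interval of length $O(2^{-L})$ then has $F\pi\mm$-measure at most $2^{-(\min\{1,d_1+d_2\}-\eps)L}$. Hence such an interval meets $O(2^{(s+\eps)L})$ of the sets $F\circ f_u([0,1]^2)$, $u\in\cW_L$.

Let $\Gamma=\{x_1=g(x_2)\}$, and let $j$ be large in terms of $L$. If $w\in\cW_j$, then the part of $\Gamma$ inside $f_w([0,1]^2)$ lies within $2^{-j-L}$ of a tangent line $\{F=0\}$. Here $F$ is affine, and $F_w\in\cF(C)$ with $C$ depending only on $g$ and the systems. Applying the previous bound to $F_w$, we see that the number of cylinders meeting $\Gamma$ grows by a factor $O(2^{(s+\eps)L})$ from level $j$ to level $j+L$. Letting $L\to\infty$ and then $\eps\to0$ proves the claim for attractors.

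In general, let $t>\dim_HA$. By compactness, the symbolic set defining $A$ is covered by finitely many cylinders $[u]$ with $\sum r_u^t<1$. By invariance, each word occurring in that set is a concatenation of these words, up to a remainder of bounded length. So the sum of $r_u^t$ over the occurring words of length $\ell$ tends to $0$ as $\ell\to\infty$. For large $\ell$, these words define a non-overlapping, fully nonlinear system whose attractor contains $A$ and has dimension at most $t$. (If there is only one such word, then $A$ is a point.) The same argument applies to $B$, and the general case follows.
\end{proof}

\begin{example}
The maps $1/(2+x)$ and $1/(3+x)$ preserve $[0.29,0.44]$, and $2.29^{-0.72}+3.29^{-0.72}<1$. So the set of numbers whose partial quotients are all $2$ or $3$ has dimension less than $0.36$. By Corollary \ref{cor:slices}, it meets the middle-thirds set, and every image of it under a $C^1$ diffeomorphism, in a set of upper box dimension zero.
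\end{example}

\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang. Absolutely continuous convolutions and projections of fractal measures. Preprint, arXiv:2609.36035, 2026.

\bibitem{BKT} B. B\'ar\'any, I. Kolossv\'ary and S. Troscheit. On exponential separation of analytic self-conformal sets on the real line. Preprint, 2025.

\bibitem{Bo} R. Bowen. \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}. Lecture Notes in Math. 470, Springer, 1975.

\bibitem{CS} E. Corso and P. Shmerkin. Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\R^d$. Preprint, 2024.

\bibitem{Fu} H. Furstenberg. Intersections of Cantor sets and transversality of semigroups. In \emph{Problems in Analysis}, pages 41--59. Princeton University Press, 1970.

\bibitem{Ho} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math. (2)}, 180:773--822, 2014.

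\bibitem{HS} M. Hochman and P. Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math. (2)}, 175:1001--1059, 2012.

\bibitem{Mo} C. G. Moreira. Geometric properties of images of cartesian products of regular Cantor sets by differentiable real maps. \emph{Math. Z.}, 303, 2023.

\bibitem{NPS} F. Nazarov, Y. Peres and P. Shmerkin. Convolutions of Cantor measures without resonance. \emph{Israel J. Math.}, 187:93--116, 2012.

\bibitem{OA} OpenAI. The entropy-rate dimension formula for self-similar measures on the line. Preprint, github.com/openai/math, 2026.

\bibitem{Ra} A. Rapaport. Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\R$. Preprint, 2024.

\bibitem{RS} E. Rossi and P. Shmerkin. On measures that improve $L^q$ dimension under convolution. \emph{Rev. Mat. Iberoam.}, 36, 2020. Numbering as in arXiv:1812.05660.

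\bibitem{Sh} P. Shmerkin. On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions. \emph{Ann. of Math. (2)}, 189:319--391, 2019.

\bibitem{SU} P. Shmerkin and S. Usuki. Markov-driven self-similar measures and non-homogeneous slicing. Preprint, arXiv:2611.00962, 2026.

\bibitem{Us} S. Usuki. The $L^q$ dimension of stationary measures for M\"obius iterated function systems. Preprint, 2025.

\bibitem{Wu} M. Wu. A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets. \emph{Ann. of Math. (2)}, 189:707--751, 2019.

\end{thebibliography}

\end{document}
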